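# The integrality gap of directed feedback vertex set is superlogarithmic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seymour proved in 1995 that the standard linear relaxation of directed feedback vertex set has integrality gap $O(\log n\log\log n)$. The best known lower bound was $\Omega(\log n)$. We show that the gap is not $O(\log n)$: it is $\Omega\big(\log n\sqrt{\log\log n/\log\log\log n}\big)$. The same lower bound holds for feedback arc set and for the loss of directed low-diameter decompositions.

## 1. Introduction

Let $\mathrm{fvs}(D)$ be the least size of a vertex set meeting every directed cycle of a digraph $D$. Let $\mathrm{fvs}^*(D)$ be the least total weight of a nonnegative vertex weighting in which every directed cycle has weight at least 1. By duality, this is the value of a maximum fractional packing of directed cycles.

**Previous results.** Seymour [13] proved that $\mathrm{fvs}=O(\mathrm{fvs}^*\log \mathrm{fvs}^*\log\log \mathrm{fvs}^*)$. Even, Naor, Schieber and Sudan [8] turned this into $O(\log n\log\log n)$-approximation algorithms for feedback vertex and arc sets. Expander constructions give gap $\Omega(\log n)$; see [8, 13].

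The same two bounds are the best known for directed low-diameter decompositions, a central tool for negative-weight shortest paths [4]. Bringmann, Fischer, Haeupler and Latypov [5] achieved loss $O(\log n\log\log n)$, while the optimal loss in undirected graphs is $\Theta(\log n)$ [3]. For several layout problems, a refinement of Seymour's method recently reached $O(\log n)$ [2]. To my knowledge, it has remained open whether $O(\log n)$ holds for directed feedback sets or directed decompositions. We show that it does not.

**New results.** Logarithms are to base 2. Put
$$\psi(x)=\log x\,\sqrt{\frac{\log\log x}{\log\log\log x}}.$$

**Theorem 1.** There is $c>0$ with the following property. For every sufficiently large $n$, there are an $n$-vertex digraph $D$ and a number $g>0$ such that every directed cycle of $D$ has length at least $g$, and
$$\mathrm{fvs}(D)\ \ge\ c\,\psi(n)\,\frac ng\ \ge\ c\,\psi(n)\,\mathrm{fvs}^*(D).$$

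Consider a digraph with positive arc lengths and a number $\Delta>0$. A *low-diameter decomposition with loss $\beta$* is a random set of arcs containing each arc $e$ with probability at most $\beta\,\mathrm{len}(e)/\Delta$. After its removal, any two vertices in the same strong component must be at distance at most $\Delta$ in the original digraph.

**Corollary 2.**

1. There are digraphs with $\mathrm{fvs}^*\to\infty$ and $\mathrm{fvs}=\Omega(\mathrm{fvs}^*\,\psi(\mathrm{fvs}^*))$.
2. The cycle relaxation of weighted feedback arc set has integrality gap $\Omega(\psi(n))$.
3. Directed low-diameter decompositions require loss $\Omega(\psi(n))$ in the worst case.

We do not determine the exact order of the gap, which now lies between $\psi(n)$ and $\log n\log\log n$.

**The idea.** Our construction resembles the iterated substitution $D\mapsto C_4(D)$ that Aboulker, Charbit and Naserasr [1, §§2 and 6.1] use to force large dichromatic number without directed triangles. Substitution creates no short cycles, yet at every stage an acyclic set must miss an entire substituted copy. The losses therefore accumulate.

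Plain iteration cannot beat $\log n$, because the logarithms of the sizes accumulate too. We let the stages overlap. Each stage involves $m$ expander coordinates of geometrically increasing log-size, and a larger coordinate serves for more stages. This lengthens cycles by a factor of order $m$. The main work is to show that a feedback set cannot cut all $m$ scales with the same vertices. Such sharing is possible for ordinary tilings [11]. Here the order of the substitutions limits it, through an orthogonality argument.

The choice of scales was suggested by an example of Kannan and Lovász [10]. We also use min-hashing [6] and a pigeonhole over scales in the spirit of coarse differentiation [7]. A different amplification of lexicographic products, with Ramsey-theoretic applications, appears in [9]. The only substantial external result needed for Theorem 1 is the expansion of $\mathrm{SL}_2(\mathbb F_p)$.

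## 2. The digraph

Throughout, $m$ is a sufficiently large integer and implied constants are absolute. Let
$$R=m^6,\qquad N=R^m,\qquad H=2^N,\qquad Q=N^6.$$
Fix an integer $a$ with $N\le a\le N^2$, and put $T=aN^2$.

### The tree

Take the complete $R$-ary tree with levels $1,\dots,m$, where the leaves form level 1. Level $j$ has $N/R^j$ nodes. For numbers $q_i$ indexed by nodes, $\bar q_j$ denotes their average over level $j$.

Number the $L=N/R$ leaves from left to right and call them *times*. The leaves in the subtree of a node $i$ form an interval $[\mathrm{first}(i),\mathrm{last}(i)]$. At time $\tau$, node $i$ is

- *exposed* if $\mathrm{first}(i)\le\tau$;
- *current* if $\mathrm{first}(i)\le\tau\le\mathrm{last}(i)$.

Each level has exactly one current node.

Put $a_j=aR^j$ and $M_j=N^2/R^j$, so that $a_jM_j=T$. For a node $i$ at level $j$ we write $M_i=M_j$, and similarly for other objects attached to levels. Note that
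$$\sum_{i\text{ at level }j}\frac1{M_i}=\frac1N. \tag{1}$$

### The coordinates

For each level $j$, choose a prime $p$ with $2^{4a_j}<p<2^{4a_j+1}$. Let
$$\Gamma_j=\mathrm{SL}_2(\mathbb F_p),\qquad S=\left\{\begin{pmatrix}1&1\\0&1\end{pmatrix},\begin{pmatrix}1&0\\1&1\end{pmatrix}\right\}.$$
By Selberg's theorem, the corresponding Cayley graphs are expanders [12, §4.4]. Equivalently, there is an absolute constant $C_0$ such that every $\Phi:\Gamma_j\to\ell_1$ satisfies
$$\mathbb E\|\Phi(\gamma)-\Phi(\gamma')\|_1\le C_0\,\mathbb E\|\Phi(\gamma)-\Phi(\gamma s)\|_1, \tag{2}$$
where $\gamma,\gamma'\in\Gamma_j$ and $s\in S$ are independent and uniform. To obtain (2), apply edge expansion to the level sets of each coordinate of $\Phi$.

Let $X_j$ be the graph on $\Gamma_j\times S\times\{1,\dots,M_j\}$ with edges
$$(\gamma,s,u)\sim(\gamma,s,u+1)\qquad\text{and}\qquad(\gamma,s,M_j)\sim(\gamma s,s',1)\quad(s'\in S).$$
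Left multiplication by an element of $\Gamma_j$ is an automorphism of $X_j$.

**Lemma 3.** There is $\sigma_j\in\Gamma_j$ such that $\mathrm{dist}(z,\sigma_j^qz)\ge T$ for all $z\in X_j$ and $1\le q\le4^N$.

*Proof.* At most $5^{a_j}$ group elements have word length at most $a_j$. For fixed $q$, the expression $\zeta^q+\zeta^{-q}$ takes any given value for at most $2q$ elements $\zeta\in\mathbb F_p^*$. Since $2\cdot16^N5^{a_j}<p-1$, we can choose $\sigma_j=\mathrm{diag}(\zeta,\zeta^{-1})$ so that no $\sigma_j^q$ with $1\le q\le 4^N$ has the trace of such a short word. Thus $\sigma_j^q$ moves every vertex of the Cayley graph by at least $a_j+1$.

Give the Cayley edges unit length. Place $(\gamma,s,u)$ at the midpoint of the $u$-th of $M_j$ equal pieces of the edge from $\gamma$ to $\gamma s$. Each such point is moved by at least $a_j$, while adjacent vertices of $X_j$ are placed at distance at most $1/M_j$. ∎

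In particular, every $\sigma_j$-orbit has more than $4^N$ points. Partition each orbit into *blocks* of the form $z,\sigma_jz,\dots,\sigma_j^{r-1}z$ with $H\le r\le2H$.

Let $X=\prod_iX_i$, with one factor for each node, and let $\mu$ be its uniform probability measure. Define
$$d(x,y)=\sum_{j=1}^m\ \max_{i\text{ at level }j}\mathrm{dist}(x_i,y_i).$$
Define $d_\tau$ in the same way, using only the nodes exposed at time $\tau$.

We call $y$ a *$\tau$-jump* of $x$ if $y_i=\sigma_i^{q_i}x_i$ for every node $i$ exposed at time $\tau$, where

- $0\le q_i\le2H$;
- $q_i=0$ unless $i$ is current;
- $q_i>0$ for at least $m/4$ nodes.

### The arcs

The digraph $D_0$ has vertex set $V=X\times\{-Q,\dots,Q\}^L$. We call the last $L$ entries *counters*. There is an arc of time $\tau$ from $(x,c)$ to $(y,c')$ if $c_t=c'_t$ for all $t<\tau$ and one of the following holds:

- **step:** $c'_\tau>c_\tau$ and $d_\tau(x,y)\le4$;
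- **jump:** $y$ is a $\tau$-jump of $x$.

As in a substitution, an arc of time $\tau$ imposes no condition on later counters or on unexposed coordinates.

**Lemma 4.** We have $\log|V|\le14maN$, and every directed cycle of $D_0$ has length at least $mT/16$.

*Proof.* The size bound follows from $|X_j|\le2^{13a_j}$, $\sum_ia_i=maN$ and $(2Q+1)^L\le2^N$.

Suppose a cycle has length $g<mT/16$. Fix a time and a type for each of its arcs, and let $\tau$ be the least time used. Some arc is a jump of time $\tau$, since otherwise counter $\tau$ would increase and never decrease around the cycle. This jump has $q_i>0$ at $m/4$ or more nodes, all in different levels.

Fix such a node $i$. It is exposed at the time of every arc of the cycle. The total exponent $q$ applied to coordinate $i$ by jumps satisfies $1\le q\le2Hg\le4^N$. Since $\sigma_i$ is an isometry, Lemma 3 shows that the steps move coordinate $i$ a total distance of at least $T$. Summing over these nodes gives $4g\ge mT/4$, a contradiction. ∎

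Our goal is to prove $\mathrm{fvs}(D_0)=\Omega(|V|\sqrt m/N)$.

## 3. From an acyclic set to labels

**Lemma 5.** Suppose $U\subseteq V$ induces an acyclic digraph and $|U|=(1-\varepsilon)|V|$. Then there are functions $\lambda_1,\dots,\lambda_L$ on $X$ and a set $W\subseteq X$ with $\mu(W)\le13\varepsilon+N^{-2}$ such that:

- **(L1)** $\lambda_\tau$ depends only on the coordinates exposed at time $\tau$;
- **(L2)** if $x\notin W$, then every $\lambda_\tau$ is constant on $\{y:d(x,y)\le2\}$;
- **(L3)** if $x,y\notin W$ and $y$ is a $\tau$-jump of $x$, then $\lambda_\tau(x)\ne\lambda_\tau(y)$.

*Proof.* Rank $U$ by $1,\dots,|U|$ so that ranks increase along arcs. Independently and uniformly, choose a counter vector $c$, an integer $r\in\{1,\dots,Q-1\}$, and an ordering $\prec$ of the ranks.

For $x\in X$ and $|e|\le Q$, consider the vertices of $U$ that agree with $x$ on the coordinates exposed at time $\tau$ and whose first $\tau$ counters are $c_1,\dots,c_{\tau-1},e$. Let $\mathrm{rk}_\tau(x,e)$ be their least rank, if there are any. Let $F_\tau(e)$ be the set of $x$ for which there are none.

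Write $F_\tau=F_\tau(c_\tau)$ and $F_0=\emptyset$. Then $F_0\subseteq F_1\subseteq\dots\subseteq F_L$ and $\mathbb E\mu(F_L)=\varepsilon$.

Whenever both sides are defined,
$$\mathrm{rk}_\tau(x,e)<\mathrm{rk}_\tau(y,e') \tag{3}$$
if $e<e'$ and $d_\tau(x,y)\le4$, and also if $y$ is a $\tau$-jump of $x$.

For $t\ge1$, let $I_{\tau,t}(x)$ be the integer interval $[\mathrm{rk}_\tau(x,-t),\mathrm{rk}_\tau(x,t)]$, when both ends are defined. These intervals increase with $t$. Define $\lambda_\tau(y)$ to be the $\prec$-first element of
$$\bigcup_{x':\,d_\tau(x',y)\le2}I_{\tau,r}(x'), \tag{4}$$
omitting undefined intervals. If the union is empty, put $\lambda_\tau(y)=0$. Property (L1) is clear.

Let $W$ be the set of $x$ such that, for some $\tau$, either

- (a) one of $I_{\tau,r}(x)$ and $I_{\tau,r+1}(x)$ is undefined; or
- (b) both are defined, and the $\prec$-first element of $I_{\tau,r+1}(x)$ lies outside $I_{\tau,r}(x)$.

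If $x\notin W$ and $d(x,y)\le2$, then (4) contains $I_{\tau,r}(x)$ and, by (3), is contained in $I_{\tau,r+1}(x)$. Hence $\lambda_\tau(y)$ is the $\prec$-first element of $I_{\tau,r}(x)$. This proves (L2). It also proves (L3), because by (3) the intervals of a point and of its $\tau$-jump are disjoint.

It remains to bound $\mathbb E\mu(W)$. Let $e$ be one of $\pm r,\pm(r+1)$. Its distribution is pointwise at most three times the uniform distribution on $\{-Q,\dots,Q\}$. Therefore
$$\mathbb E\mu(F_\tau(e)\setminus F_{\tau-1})\le3\,\mathbb E\mu(F_\tau\setminus F_{\tau-1}).$$
A point satisfying (a) lies in $F_L$ or in one of these sets $F_\tau(e)\setminus F_{\tau-1}$. Telescoping over $\tau$, such points have expected measure at most $\varepsilon+12\varepsilon$.

Given $x,\tau,c,r$ with both intervals defined, (b) has probability
$$1-\frac{|I_{\tau,r}(x)|}{|I_{\tau,r+1}(x)|}\le\ln\frac{|I_{\tau,r+1}(x)|}{|I_{\tau,r}(x)|}.$$
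The sum of these terms over $r$ is at most $\ln|V|$. So (b) contributes at most $L\ln|V|/(Q-1)\le N^{-2}$. Some outcome therefore has the required bound on $\mu(W)$. ∎

**Proposition 6.** If (L1)–(L3) hold, then $\mu(W)=\Omega(\sqrt m/N)$.

We prove this in the next two sections. Write $\mu(W)=k/N$. We may assume that $k\le\sqrt m$.

## 4. Passing to a random box

Call a function or set *$i$-adapted* if it depends only on the coordinates exposed at time $\mathrm{last}(i)$. If $\mathrm{first}(i')>\mathrm{last}(i)$, then an $i$-adapted function does not depend on any coordinate in the subtree of $i'$.

The function $\Lambda_i=(\lambda_1,\dots,\lambda_{\mathrm{last}(i)})$ is $i$-adapted. The *$i$-block* of $x\in X$ consists of the points obtained by varying $x_i$ within its block. Call $x$ *$i$-rare* if fewer than $m^2$ points of its $i$-block share its value of $\Lambda_i$. Let $r_i$ be the measure of the $i$-rare points.

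**Lemma 7.** $\sum_j\bar r_j\ge m/2$.

*Proof.* Fix $\tau$. For each current node $i$, split every $i$-block into classes according to $\lambda_\tau$. Define a permutation $\pi_i$ of $X$ as follows. It fixes the points of classes of size less than $m^2$. In every other class, it sends each point to the next one in block order, with the last point wrapping around to the first.

The fixed points of $\pi_i$ are $i$-rare. The points that wrap around have measure at most $m^{-2}$.

Apply these $m$ permutations in succession to a uniform point. All intermediate points are uniform and have the same value of $\lambda_\tau$. Let $K$ count the coordinates that move. By (L3), if $K\ge m/4$, then some move wraps around or one of the two end points is in $W$. Hence
$$m-\sum_{i\text{ current}}r_i\ \le\ \mathbb EK\ \le\ \frac m4+m\Big(\frac1m+2\mu(W)\Big)\ \le\ \frac m2.$$
Now average over $\tau$. ∎

Independently for each node $i$, choose $(\gamma,s,u)\in X_i$ and $s'\in S$ uniformly. Let $\varphi_i(0),\dots,\varphi_i(M_i)$ be the forward path from $(\gamma,s,u)$ to $(\gamma s,s',u)$. This gives a random map
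$$\varphi:\Omega\to X,\qquad \Omega=\prod_i\{0,\dots,M_i\}.$$
For each fixed $y\in\Omega$, the point $\varphi(y)$ is uniform in $X$. Also $|\Omega|\le N^{4N/R}$, so
$$m^2|\Omega|/H\le1/4. \tag{5}$$
From now on, probabilities refer to $\varphi$ and, where relevant, an independent uniform point of $\Omega$.

**Lemma 8.** There are an absolute constant $\eta>0$ and functions $f_i:\Omega\to\{0,1\}$, depending on $\varphi$, with the following properties. For fixed $\varphi$, each $f_i$ is a function of $\Lambda_i\circ\varphi$, and so is $i$-adapted. Moreover, the numbers
$$\theta_i=\mathbb E[f_i(y)\mid y_i=M_i]-\mathbb E[f_i(y)\mid y_i=0]$$
satisfy $\bar\theta_j\ge\eta$ for at least $\eta m$ levels $j$.

*Proof.* Fix $i$ and all paths other than $\varphi_i$. For $z\in X_i$, let $\nu_z$ be the distribution of $\Lambda_i(x)$ when $x_i=z$ and the other coordinates are independent uniform points of their paths. Its support has size at most $|\Omega|$. Write $\|\cdot\|$ for the total variation norm.

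Set $f_i(y)=1$ exactly when $\Lambda_i(\varphi(y))$ is more likely under $\nu_{\varphi_i(M_i)}$ than under $\nu_{\varphi_i(0)}$. Then
$$\theta_i=\mathbb E\|\nu_{\varphi_i(M_i)}-\nu_{\varphi_i(0)}\|.$$

Fix the third entry $u$ of $z$ and omit it from the notation. Put $\beta=\mathbb E\|\nu_{\gamma,s}-\nu_{\gamma s,s'}\|$ and $\Phi(\gamma)=\mathbb E_s\nu_{\gamma,s}$. Convexity gives $\mathbb E\|\nu_{\gamma,s}-\Phi(\gamma s)\|\le\beta$. Since $(\gamma s,s')$ is uniform, the triangle inequality gives in turn
$$\mathbb E\|\nu_{\gamma,s}-\Phi(\gamma)\|\le2\beta,\qquad \mathbb E\|\Phi(\gamma)-\Phi(\gamma s)\|\le3\beta.$$
By (2), independent uniform points $z,z'$ with third entry $u$ satisfy
$$\mathbb E\|\nu_z-\nu_{z'}\|\le(4+3C_0)\beta.$$

On the other hand, $\|\nu_z-\nu_{z'}\|$ is at least the mass that $\nu_z$ places outside the support of $\nu_{z'}$. For fixed $z'$, any $i$-block contains at most $m^2|\Omega|$ points that are $i$-rare and have their $\Lambda_i$-value in that support. Each block has at least $H$ points and a constant third entry. Averaging over $u$ and the other paths, and using (5), we get
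$$(4+3C_0)\,\theta_i\ge r_i-1/4.$$
By Lemma 7, $\sum_j\bar\theta_j\ge2\eta m$ for $\eta=1/(8(4+3C_0))$. The claim follows because $\bar\theta_j\le1$. ∎

### Boundaries and short runs

Let $Z$ be the set of $x\in X$ such that some $\lambda_\tau$ is nonconstant on $\{y:d(x,y)\le1\}$. Process the nodes of each level from left to right, defining
$$Z_i=Z\cup\bigcup_{i'\text{ earlier in the level of }i}B_{i'},$$
and letting $B_i$ be the set of points outside $Z_i$ that enter $Z_i$ by moving coordinate $i$ along one edge.

All these points are within $d$-distance 1 of $Z$, since $d$ takes a maximum within each level. By (L2) they lie in $W$. The sets $B_i$ of one level are disjoint. With $\kappa_i=M_i\,\mu(B_i)$, equation (1) gives
$$\bar\kappa_j\le k\quad\text{for every }j. \tag{6}$$

We use the same letters for the preimages of these sets under $\varphi$. An *$i$-line* of $\Omega$ is obtained by varying only coordinate $i$. If any $f_{i'}$ differs at two consecutive points of a line, then both points lie in $Z$.

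If an interval of an $i$-line meets $Z_i$, then either its first point lies in $Z_i$ or a point before its last lies in $B_i$. So for a fixed interval of $t+1$ points,
$$\mathbb P(\text{the interval meets }Z_i)\le\mu(W)+t\kappa_i/M_i. \tag{7}$$

For each level $\ell$, define the integers
$$h_\ell=M_\ell/m^2,\qquad b_\ell=h_\ell/m,\qquad w_\ell=m^5h_\ell.$$
Then $w_\ell\le b_j$ whenever $j<\ell$.

A *run* is a maximal interval of an $i$-line disjoint from $Z_i$. For $i$ at level $j<\ell$, put
$$\rho_i(\ell)=\mathbb E\sum_{\substack{\text{runs }I\text{ of a fixed }i\text{-line}\\|I|\le2w_\ell}}\min\{1,|I|/h_\ell\}.$$
This does not depend on the line chosen.

Each run contributes at most 3 in total over all $\ell>j$. Indeed, the levels with $h_\ell\ge|I|$ contribute a geometric series with sum at most 2, and at most one level has $h_\ell<|I|\le2w_\ell$. A contributing run is not the whole line, so it contains a point of $B_i$. The expected number of such points on a line is $(M_i+1)\mu(B_i)\le2\kappa_i$. Therefore
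$$\sum_{\ell>j}\bar\rho_j(\ell)\le6k. \tag{8}$$

## 5. Many levels need separate boundaries

We now find many almost disjoint subsets of $W$. When the node $i$ is understood, $y[s,t]$ denotes the interval of points obtained by adding $s,s+1,\dots,t$ to coordinate $i$ of $y$. An *$i$-fibre* is obtained by fixing all coordinates outside the subtree of $i$.

A *pivot set* for $i$ is a set $P_i\subseteq\Omega$, depending on $\varphi$, such that for every $\varphi$:

- **(P1)** $P_i$ is $i$-adapted.
- **(P2)** $P_i$ has density at most $1/(M_i+1)$ in every $i$-fibre.
- **(P3)** Distinct points of $P_i$ on an $i$-line are more than $2b_i$ apart.
- **(P4)** If $y\in P_i$, then $y[-b_i,b_i]\subseteq\Omega$, and for each $1\le t\le b_i$ the function $f_i$ takes each of its two values at least $t/2$ times on $y[-t+1,t]$.

Taking $t=1$ in (P4) shows that $P_i\subseteq W$. Define the *mass* of $P_i$ to be $p_i=(M_i+1)\,\mathbb P(y\in P_i)$.

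**Lemma 9.** Let $J$ be a set of levels below $\ell$, and suppose pivot sets are given for all nodes at those levels. Then each node $v$ at level $\ell$ has a pivot set, disjoint from the given pivot sets of its descendants, such that
$$\bar p_\ell\ \ge\ \bar\theta_\ell-2\sum_{j\in J}\bar\rho_j(\ell)-O(m^{-1/2}).$$

*Proof.* Fix $v$. Write $h,b,w$ for $h_\ell,b_\ell,w_\ell$, and let $\mathcal D$ be the set of descendants of $v$ at levels in $J$. Write points of $\Omega$ as $(y,u)$, where $u$ is coordinate $v$. Let $\langle\cdot\rangle$ denote averaging over the coordinates of the proper descendants of $v$, with $\varphi$ and all other coordinates fixed.

**Step 1: constructing $P_v$.** Divide each $v$-line into the $m^2$ *columns*
$$\{y\}\times[u,u+h],\qquad u=0,h,\dots,M_v-h.$$
A column is *good* if

- (a) $f_v(y,u)=0$ and $f_v(y,u+h)=1$;
- (b) $f_v$ is constant on its first $b+1$ points and on its last $b+1$ points;
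- (c) $\{y\}\times[u,u+h)$ meets no $P_i$ with $i\in\mathcal D$.

In each good column, select the first point $(y,u^*)$ maximizing $\sum_{t=u}^{u^*}(1-2f_v(y,t))$. By (a) and (b), $u+b\le u^*<u+h-b$, which gives (P3). By maximality, for $t\le b$ at least half the values on $(u^*-t,u^*]$ are 0, and at least half the values on $(u^*,u^*+t]$ are 1. This gives (P4).

In each $v$-fibre, keep as many selected points as (P2) allows, in a fixed order. The resulting set $P_v$ is $v$-adapted, so it is a pivot set. By (c), it is disjoint from every $P_i$ with $i\in\mathcal D$. Its mass is
$$p_v=\mathbb E\min\{1,\langle\text{number of good columns over }y\rangle\}.$$

For a fixed $u$, put $G_e(y)=f_v(y,u+eh)$ for $e=0,1$, and let $A$ be the set of $y$ for which (c) fails. Then
$$\mathbf 1_{\text{good}}\ \ge\ (G_1-G_0)-(G_1-G_0)\mathbf 1_A-\mathbf 1_{\text{(b) fails}}.$$
Summed over $u$, the first term telescopes to $f_v(y,M_v)-f_v(y,0)$, which is at most 1 and has mean $\theta_v$. Bounding the last term by (7), we obtain
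$$p_v\ \ge\ \theta_v-\sum_u\mathbb E\big|\langle(G_1-G_0)\mathbf 1_A\rangle\big|-2m^2\mu(W)-\frac{2\kappa_v}m. \tag{9}$$
In Steps 2 and 3 we fix $u$ and bound the corresponding summand.

**Step 2: smoothing $A$.** Order $\mathcal D$ by nondecreasing $\mathrm{last}(i)$. Assign each $y\in A$ to the first $i$ such that $P_i$ meets $\{y\}\times[u,u+h)$. This partitions $A$ into sets $A_i$, and $A_i$ is $i$-adapted. By (P3), and because $w\le b_i$,
$$\text{any }2w+1\text{ consecutive points of an }i\text{-line contain at most }h\text{ points of }A_i. \tag{10}$$

Let $\alpha_i$ be the average of $\mathbf 1_{A_i}$ over the coordinates in the subtree of $i$, and put $\alpha=\sum_i\alpha_i$. By (P2), $\alpha_i\le h/M_i$. The sum of $1/M_i$ over the descendants of $v$ at any one level is $1/M_v$. Hence, pointwise,
$$0\le\alpha\le|J|\,h/M_v\le1/m. \tag{11}$$

*Claim.* For each $i\in\mathcal D$ and $y\in A_i$, let $I(y)\subseteq y[-w,w]$ be an interval of the $i$-line with at least $w$ points. Suppose its position relative to $y$ is chosen by an $i$-adapted rule. Put
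$$\xi_i=\sum_{y\in A_i}\frac{\mathbf 1_{I(y)}}{|I(y)|},\qquad \xi=\sum_i\xi_i.$$
Then $\mathbb E|\xi-\alpha|\le m^{-5/2}$.

To prove the claim, fix $\varphi$. The function $\xi_i-\alpha_i$ is $i$-adapted, and its average over the coordinates in the subtree of $i$ is zero. If $i'$ lies to the right of $i$ in the same level, then $\xi_i-\alpha_i$ does not depend on the subtree of $i'$. So the functions $\xi_i-\alpha_i$ of one level are pairwise orthogonal.

By (10), $0\le\xi_i\le h/w=m^{-5}$. Thus
$$\mathbb E(\xi_i-\alpha_i)^2\le\mathbb E\xi_i^2\le m^{-5}h/M_i.$$
The sum of $\xi_i-\alpha_i$ over one level therefore has $L^2$-norm at most $m^{-7/2}$. There are at most $m$ levels, which proves the claim.

**Step 3: replacing $\mathbf 1_A$ by $\alpha$.** Let $Y$ be the set of $y$ whose column meets $Z_v$. For $y\notin Y$, all the functions $f_i$, including $f_v$, are constant on the column.

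Fix $e\in\{0,1\}$. Call $y\in A_i$ *flat* if $f_i(\cdot,u+eh)$ is constant on $y[-w,w]$.

If $y\in A_i$, then $(y,u')\in P_i$ for some height $u'$ in the column. By (P4), $f_i(\cdot,u')$ takes each value on at least a quarter of $y[-w+1,w]$. If $y$ is flat, at least a quarter of this interval therefore lies in $Y$. Applying the claim with $I(y)=y[-w+1,w]$, and using (11), gives
$$\mathbb P(y\in A\text{ is flat})\le4\,\mathbb E[\mathbf 1_Y\xi]\le\frac{4\,\mathbb P(Y)}m+4m^{-5/2}. \tag{12}$$

Now make a second choice of intervals. For $y\in A_i$, let
$$I(y)=\begin{cases}y[0,w]&\text{if }f_i(\cdot,u+eh)\text{ is nonconstant on }y[-w,0],\\ y[-w,0]&\text{otherwise.}\end{cases}$$
This rule is $i$-adapted. Call $y$ *pinched* if it is not flat and $G_e$ is nonconstant on $I(y)$.

If $y\in A_i$ is pinched, then at height $u+eh$ the function $f_v$ changes on one of $y[-w,0]$ and $y[0,w]$, and $f_i$ changes on the other. So both intervals meet $Z_i$. Thus $(y,u+eh)$ lies either in $Z_i\subseteq W$ or in a run $I$ with $|I|\le2w$. By (10), such a run contains at most $\min\{|I|,h\}$ points of $A_i$. Hence
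$$\mathbb P(y\in A\text{ is pinched})\le\mu(W)+h\sum_{i\in\mathcal D}\frac{\rho_i(\ell)}{M_i}. \tag{13}$$

If $y\in A$ is neither flat nor pinched, then $G_e(y)$ equals the average of $G_e$ over $I(y)$. So, for the function $\xi$ defined by the second choice, $\mathbb E|\langle G_e\mathbf 1_A\rangle-\langle G_e\xi\rangle|$ is at most the sum of (12) and (13). Applying the claim again gives
$$\mathbb E\big|\langle G_e\mathbf 1_A\rangle-\langle G_e\alpha\rangle\big|\le\frac{4\,\mathbb P(Y)}m+5m^{-5/2}+\mu(W)+h\sum_{i\in\mathcal D}\frac{\rho_i(\ell)}{M_i}.$$

The function $\alpha$ is the same for $e=0$ and $e=1$, and $|(G_1-G_0)\alpha|\le\mathbf 1_Y/m$ by (11). Therefore
$$\mathbb E\big|\langle(G_1-G_0)\mathbf 1_A\rangle\big|\le\frac{9\,\mathbb P(Y)}m+10m^{-5/2}+2\mu(W)+2h\sum_{i\in\mathcal D}\frac{\rho_i(\ell)}{M_i}. \tag{14}$$

**Step 4: summing.** By (7), $\sum_u\mathbb P(Y)\le m^2\mu(W)+\kappa_v$. Sum (14) over the $m^2$ values of $u$ and substitute into (9). Since $\mu(W)\le\sqrt m/N$, this gives
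$$p_v\ \ge\ \theta_v-2\sum_{i\in\mathcal D}\frac{M_v}{M_i}\rho_i(\ell)-\frac{11\kappa_v}m-O(m^{-1/2}).$$
Node $v$ has exactly $M_j/M_v$ descendants at level $j$. Averaging over $v$ and using $\bar\kappa_\ell\le k\le\sqrt m$ proves the lemma. ∎

**Proof of Proposition 6.** Start with $J=\emptyset$ and examine the levels $\ell=1,\dots,m$ in order. If
$$\bar\theta_\ell\ge\eta\qquad\text{and}\qquad\sum_{j\in J}\bar\rho_j(\ell)\le\eta/8,$$
construct pivot sets at level $\ell$ by Lemma 9 and add $\ell$ to $J$. Every level added has $\bar p_\ell\ge\eta/2$.

Let $J$ now be the final set. By (8), at most $48k|J|/\eta$ levels fail the second condition. Lemma 8 then gives
$$\eta m\le|J|\,(1+48k/\eta). \tag{15}$$
In particular, $J$ is nonempty.

The pivot sets of a node and of one of its descendants are disjoint. For any other two distinct nodes, we may assume $\mathrm{last}(i)<\mathrm{first}(i')$. By (P1), $P_i$ is a union of $i'$-fibres. By (P2), $P_i\cap P_{i'}$ then has density at most $1/(M_iM_{i'})$.

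All pivot sets lie in $W$. Inclusion–exclusion and (1) give
$$\frac kN=\mu(W)\ \ge\ \sum_{j\in J}\frac{\bar p_j}{2N}-\Big(\frac mN\Big)^2\ \ge\ \frac{\eta|J|}{5N}.$$
So $|J|\le5k/\eta$. Substituting this into (15) yields $k=\Omega(\sqrt m)$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Lemma 5 and Proposition 6 give $\mathrm{fvs}(D_0)=\Omega(|V|\sqrt m/N)$.

Given a large $n$, choose the largest $m$ with $14mN^2\le\log n$. Then choose the largest integer $a$ with $14maN\le\log n$. We have $a\ge N$. We also have $a\le N^2$, because increasing $m$ by one multiplies $N$ by only $O(m^6)$. By Lemma 4, $|V|\le n$. Moreover,
$$\log n=\Theta(maN),\qquad\log\log n=\Theta(m\log m).$$

Let $D$ consist of $\lfloor n/|V|\rfloor$ disjoint copies of $D_0$, padded with isolated vertices to have $n$ vertices. The copies cover at least $n/2$ vertices. By Lemma 4, every directed cycle has length at least $g=maN^2/16$. Hence
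$$\frac{g\cdot\mathrm{fvs}(D)}n=\Omega(\sqrt m\cdot maN)=\Omega(\sqrt m\,\log n)=\Omega(\psi(n)).$$
The constant weighting $1/g$ shows that $\mathrm{fvs}^*(D)\le n/g$. ∎

**Proof of Corollary 2.** For these digraphs $\mathrm{fvs}\to\infty$, so $\mathrm{fvs}^*\to\infty$ by Seymour's theorem. Part 1 follows because $\mathrm{fvs}^*\le n$ and $\psi$ is eventually increasing.

For the other parts, replace each vertex $x$ of $D$ by a *split arc* $x^-x^+$, and each arc $xy$ by $x^+y^-$. The new digraph has $2n$ vertices. Each of its directed cycles uses at least $g$ split arcs, and each feedback arc set has at least $\mathrm{fvs}(D)$ arcs.

For part 2, give every arc weight 1. Assigning the value $1/g$ to split arcs and 0 to all other arcs is a fractional solution of cost $n/g$.

For part 3, give split arcs length 1 and all other arcs length $n^{-2}$, and take $\Delta=g/3$. No two distinct vertices are within distance $\Delta$ of each other in both directions. A low-diameter decomposition must therefore delete a feedback arc set. The total length is at most $n+1$, so $\mathrm{fvs}(D)\le3\beta(n+1)/g$. Hence $\beta=\Omega(\psi(n))$. ∎
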